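# Monodromy, periods and supports of cohomology classes

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $Y$ be a smooth connected complex projective variety of dimension $g$, let $L$ be an ample line bundle on $Y$, and put $S=H^0(Y,L)$. Fix $r\in\{1,\dots,g-1\}$ and put $N=g-r$. Let $\mathcal V\subset S^r$ be the open set of those $F=(F_1,\dots,F_r)$ whose zero scheme $X_F$ is smooth of dimension $N$, and let $j:X_F\to Y$ be the inclusion. Lefschetz theory gives an orthogonal decomposition
$$H^N(X_F,\mathbb C)=j^*H^N(Y,\mathbb C)\oplus H^N(X_F)_{\rm ev},$$
whose second term is the vanishing cohomology.

If the members of a family all contain a fixed subvariety, the classes supported on it are invariant under monodromy. For the family of all hypersurfaces of large degree containing a given subscheme, Otwinowska [O1] proved that the rest of the vanishing cohomology is irreducible; see also [OS] and [DF]. This paper treats the inverse problem. We start from a class with small monodromy, or with a large Hodge locus, and we find a subvariety that supports it, together with its equations.

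The *degree* of a closed subset $Z\subset X_F$ with irreducible components $Z_i$ is $\sum_i L^{\dim Z_i}\cdot Z_i$. A class $\lambda\in H^N(X_F)_{\rm ev}$ is *carried by* $Z$ if its restriction to $X_F\setminus Z$ comes from $H^N(Y,\mathbb C)$. We write $s(\lambda)$ for the least degree of a closed subset carrying $\lambda$. We allow $Z=X_F$, so $s(\lambda)\le L^g$.

Say that $(Y,L)$ has *scale at least $R$* if $L$ has a Hermitian metric whose curvature form is a Kähler form with injectivity radius at least $R$ and with sectional curvatures in $[-R^{-2},R^{-2}]$. This holds for all high multiples of a given ample bundle. It also holds for many polarizations that are not multiples of anything, notably on abelian varieties.

**In Theorems 1–3 we assume that $(Y,L)$ has scale at least $R_g$. The constants $R_g$ and $C$ depend only on $g$.**

After a linear change of the equations, $F_1,\dots,F_{r-1}$ define a smooth variety $Y'$ of dimension $N+1$, with $Y'=Y$ if $r=1$. Let $f$ be the restriction of $F_r$ to $Y'$, and put $\ell=2g+2$. The *period matrix* of $\lambda$ is the bilinear form
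$$S\times H^0(Y',K_{Y'}\otimes L^\ell)\to\mathbb C,\qquad (P,\alpha)\mapsto\Big\langle\lambda,\ \operatorname{Res}\frac{P\alpha}{f^{\ell+1}}\Big\rangle .$$
Let $\rho(\lambda)$ be its rank, $U(\lambda)\subset S$ its left kernel, and $Z(\lambda)$ the set of common zeros of $U(\lambda)$ in $X_F$. The first result is an analogue of Kronecker's theorem on Hankel matrices of finite rank.

**Theorem 1.** *For every $F\in\mathcal V$, every class $\lambda\in H^N(X_F)_{\rm ev}$ is carried by $Z(\lambda)$, and*
$$s(\lambda)\le \deg Z(\lambda)\le C\rho(\lambda),\qquad \rho(\lambda)\le C s(\lambda).$$

So finitely many periods give the equations of a support whose degree is minimal up to a bounded factor. Neither $F$ nor $\lambda$ is assumed to be general.

By a *family of codimension $c$ through $F$* we mean a smooth connected variety $T$ of dimension $\dim\mathcal V-c$, a morphism $T\to\mathcal V$ with injective differential, and a base point over $F$.

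**Theorem 2.** *Let $T$ be a family of codimension $c$ through $F$. If $\lambda\in H^N(X_F)_{\rm ev}$ generates a representation of $\pi_1(T)$ of dimension $h$, then*
$$s(\lambda)\le C(c+h).$$
*Conversely, $\lambda$ is invariant in some family of codimension at most $Cs(\lambda)$.*

The main application is to the Hodge conjecture. Let $\mathrm{Fil}$ denote the Hodge filtration. For $\lambda\in\mathrm{Fil}^pH^N(X_F)_{\rm ev}$, let $c_p(\lambda)$ be the codimension at $F$ of the analytic subset of $\mathcal V$ where the flat transport of $\lambda$ stays in $\mathrm{Fil}^p$. For $0\le m\le g$, let $\delta_m$ be the least positive value of $L^m\cdot\beta$, where $\beta$ runs over the integral Hodge classes of degree $2g-2m$ on $Y$. Thus $\delta_m\le\delta_{m+1}$ and $\delta_g=L^g$.

**Theorem 3.** *Let $p\geq1$ and $\lambda\in\mathrm{Fil}^pH^N(X_F)_{\rm ev}$.*

1. *We have $C^{-1}s(\lambda)\le c_p(\lambda)\le Cs(\lambda)$.*
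2. *Let $N=2n\ge4$, and let $\lambda$ be a rational Hodge class with $c_n(\lambda)<\delta_{n+r+2}/C$. Then $\lambda$ is the sum of an algebraic class and the restriction of a Hodge class of $Y$.*
3. *If $p>N/2$ and $\lambda\ne0$, then $c_p(\lambda)\ge\delta_{p+r}/C$.*

For fourfolds the bound in assertion 2 is $L^g/C$, which is at least a fixed fraction of $\dim\mathcal V$.

Suppose that $L=H^d$, with $H$ ample and $d\ge d_0(Y,H)$. Then $\delta_m\ge d^m$. Hence the Hodge conjecture holds, modulo classes from $Y$, up to codimension $d^{n+r+2}/C$. The closest earlier result is due to Otwinowska [O2]. It concerns hypersurfaces and reaches codimension of order $d^{n+1/a}$, where $H$ is very ample and $a=2^{h^0(Y,H)}$. In that range it bounds the degree of the cycle more precisely than we do. Assertion 3 confirms her expectation that the main theorem of [O2] extends to $p>N/2$.

The known estimates for Noether–Lefschetz loci [Gre], [V], [O2], [LM] concern multiples of a fixed bundle, or their adjoints. Allowing arbitrary polarizations gives results of a different strength: the Hodge conjecture holds up to a codimension proportional to $\dim\mathcal V$, in every dimension.

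**Theorem 4.** *There are constants $D_0$ and $\varepsilon>0$, depending only on $g$, with the following property. Let $(Y,L)$ be a very general polarized abelian variety of type $(d_1,\dots,d_g)$, with $D=d_1\cdots d_g\ge D_0$, so that $\dim\mathcal V=rD$.*

1. *If $N=2n\ge4$, every Hodge class $\lambda\in H^N(X_F)_{\rm ev}$ with $c_n(\lambda)<\varepsilon D/(d_1\cdots d_{n-2})$ is algebraic.*
2. *Suppose that the type is $(1,\dots,1,D)$. In any family of codimension $c$, every nonzero monodromy subrepresentation of the vanishing cohomology has dimension at least $\varepsilon D-c$. Outside a countable union of subvarieties of $\mathcal V$ of codimension at least $\varepsilon D$, the variety $X_F$ has no nonzero vanishing Hodge class and satisfies the Hodge conjecture.*

We do not prove algebraicity beyond the stated codimensions, nor irreducibility of the remaining monodromy.

The problem of recovering a cycle from its periods goes back to Griffiths and Harris [GH]; see [MS] for recent work. These authors use poles of order $n+1$. At that order the kernel can define a subvariety that does not even lie on $X_F$ [DV]. Theorem 1 shows that a larger, but bounded, pole order always gives a support.

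The proof has three steps.

First, we show that the product of two spaces of sections, of codimensions $a$ and $b$, has codimension $O(a+b)$ (Proposition 1). This replaces Macaulay's theorem, and it needs no divisibility of $L$. It follows from a trace inequality and an $L^2$ extension from the diagonal of $Y\times Y$. The diagonal was used to prove surjectivity of multiplication in [HT], and to estimate its norm for high powers of a bundle in [Fi].

Second, we show that $\lambda$ is invariant in the linear family $f+U(\lambda)$, and is therefore carried by $Z(\lambda)$ (Proposition 3).

Third, we bound $\rho(\lambda)$ by induction on the pole order (Proposition 4).

The last two steps develop ideas of [O2], which are partly inspired by [V]: using periods of every pole order, differentiating their relations along the family, and passing to monodromy by analytic continuation. We apply these ideas to the two kernels of a bilinear form, in place of ideals generated in low degree.

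From now on, $C$ denotes a positive constant that depends only on $g$ and may change from line to line.

## 1. Products of spaces of sections

### 1.1. Statement

Put $A_k=H^0(Y,K_Y\otimes L^k)$. For spaces of sections $U$ and $M$, let $U\cdot M$ be the span of their products.

**Proposition 1.** *There are constants $R_g$ and $\kappa$, depending only on $g$, such that the following hold when $(Y,L)$ has scale at least $R_g$.*

1. *The bundle $L$ is globally generated.*
2. *We have $H^i(Y,\Omega_Y^p\otimes L^k)=0$ for $i>0$, $p\geq0$ and $k\ge1$.*
3. *For $1\le k\le3g$ and all subspaces $U\subset S$ and $M\subset A_k$,*
$$\operatorname{codim}(U\cdot M,A_{k+1})\le\kappa\,(\operatorname{codim}U+\operatorname{codim}M).$$

The proofs of Theorems 1–3 use the metric only through these three assertions.

### 1.2. Proof of Proposition 1

Assume that $(Y,L)$ has scale at least $R\ge3$. Let $\omega$ be the curvature form of $L$, let $\Omega$ be the product Kähler form on $Y\times Y$, and let $\sigma(x,y)$ be the distance between $x$ and $y$. The full curvature tensor of $Y$ is bounded by $CR^{-2}$.

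**Lemma 1.** *There is a function $\psi\le0$ on $Y\times Y$, smooth off the diagonal and equal to $2g\log(\sigma/R)$ where $\sigma\le1$, such that $i\partial\bar\partial\psi\ge-CR^{-2}\Omega$ as currents.*

*Proof.* Suppose that $0<\sigma(x,y)<R$, and let $\gamma:[0,1]\to Y$ be the minimizing geodesic from $x$ to $y$. Parallel transport is complex linear and unitary. We use it to identify the tangent spaces along $\gamma$ with $\mathbb C^g$. Then $\gamma'$ is a constant vector $v$ with $|v|=\sigma$.

Let $\xi=(a,b)$ be a tangent vector at $(x,y)$. The Jacobi field $J$ with end values $a$ and $b$ satisfies $J''=-\mathcal RJ$, where $\|\mathcal R\|\le\sigma^2R^{-2}\le1$. It therefore differs from the affine interpolation of $a$ and $b$ by at most $\frac18\sup|J|$. Hence
$$\sup|J|\le\tfrac87|\xi|.\tag{1}$$
Put $E=\sigma^2/2$ and $w=b-a$. The variation formulas give $dE(\xi)=\langle v,w\rangle$, for the real scalar product, and
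$$\operatorname{Hess}E(\xi,\xi)=\int_0^1\big(|J'|^2-\langle \mathcal RJ,J\rangle\big)\ \ge\ |w|^2-C\sigma^2R^{-2}|\xi|^2.\tag{2}$$
The sum of the Hessians of $\log E$ at $\xi$ and at $i\xi$ is therefore at least
$$\frac{2|w|^2}{E}-\frac{\langle v,w\rangle^2+\langle v,iw\rangle^2}{E^2}-CR^{-2}|\xi|^2\ \ge\ -CR^{-2}|\xi|^2,$$
because $|v|^2=2E$. The metric is Kähler, so the function $u=\log(\sigma^2/R^2)$ satisfies $i\partial\bar\partial u\ge-CR^{-2}\Omega$ where $0<\sigma<R$.

Fix a smooth function $\theta$ with $0\le\theta'\le1$, equal to $t$ for $t\le-2$ and constant for $t\ge-1$. Put $\psi=g\,\theta(u)$. Where $\theta''(u)\neq0$ we have $|du|\le C/R$, so the required inequality holds off the diagonal. It extends across the diagonal because $\psi$ is bounded above. ∎

We now fix $R=R_g$ so large that the following conditions hold.

- For all $p$ and all $k\ge1$, the bundle $\Omega_Y^p\otimes K_Y^{-1}\otimes L^k$ is Nakano positive.
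- For all $k\ge1$, the curvature form of $(L\otimes K_Y^{-1})\boxtimes L^k$, plus $i\partial\bar\partial\psi$, is at least $\Omega/2$.
- The Hessian of $\sigma(x,\cdot)^2$ is at least the metric on the unit ball centred at $x$. This is possible by (2), with $a=0$.

Assertion 2 follows from the first condition and Nakano's vanishing theorem.

We give all spaces of sections their $L^2$ norms. Let $m:S\otimes A_k\to A_{k+1}$ be the multiplication map. Its source is the Hilbert space of holomorphic sections of $L\boxtimes(K_Y\otimes L^k)$ on $Y\times Y$, and $m$ is restriction to the diagonal.

**Lemma 2.** *For $k\ge1$ and $\beta\in A_{k+1}$, there is $\tilde\beta\in S\otimes A_k$ with $m(\tilde\beta)=\beta$ and $\|\tilde\beta\|\le C\|\beta\|$.*

*Proof.* For $\sigma(x,y)<R$, let $\tau(x,y):L_y\to L_x$ be parallel transport along the minimizing geodesic. It is a smooth function of $(x,y)$. Its covariant derivative in the direction $\xi$ has norm $|\int_0^1\omega(\gamma',J)|$. By (1), this is at most $C\sigma|\xi|$.

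Fix a smooth cut-off function $\chi$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put
$$\beta_0(x,y)=\chi(\sigma)\,(\tau(x,y)\otimes1)\,\beta(y).$$
This is a smooth extension of $\beta$, supported where $\sigma\le1$. We have $\|\beta_0\|\le C\|\beta\|$. Since $\beta$ is holomorphic, we also have $|\bar\partial\beta_0|\le C\sigma|\beta(y)|$. Volume comparison gives
$$\int_{Y\times Y}|\bar\partial\beta_0|^2e^{-\psi}\le C\int_Y|\beta(y)|^2\Big(\int_{\sigma(x,y)\le1}\sigma^{2-2g}\,dx\Big)dy\le C\|\beta\|^2.$$

By the second condition on $R$ and Hörmander's $L^2$ theorem with singular weights [Dem, Ch. 5], there is a section $\beta_1$ with
$$\bar\partial\beta_1=\bar\partial\beta_0,\qquad \int|\beta_1|^2e^{-\psi}\le C\|\beta\|^2 .$$
The section $\tilde\beta=\beta_0-\beta_1$ is holomorphic, so $\beta_1$ is smooth. The function $\sigma^{-2g}$ is not locally integrable at any point of the diagonal, so $\beta_1$ vanishes there. Thus $m(\tilde\beta)=\beta$. Finally $\|\beta_1\|\le C\|\beta\|$, because $\psi\le0$. ∎

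In particular $S\cdot A_k=A_{k+1}$ for every $k\geq1$. The system $A_{k+1}$ has no base point for large $k$, so $S$ has none. This proves assertion 1.

**Lemma 3.** *Let $(e_i)$ be an orthonormal basis of $S$, or of $A_k$ with $1\le k\le3g$. Then $\sum_i|e_i(x)|^2\le C$ for all $x\in Y$.*

*Proof.* The sum is the supremum of $|e(x)|^2$ over sections $e$ of norm one. The curvature of the line bundle in question is bounded by $C$. By the third condition on $R$, the function $|e|\exp(C\sigma(x,\cdot)^2)$ is plurisubharmonic, hence subharmonic, on the unit ball centred at $x$. This ball has bounded curvature and volume at least $1/C$. The mean value inequality [LS] gives $|e(x)|^2\le C\|e\|^2$. ∎

*End of the proof of Proposition 1.* Let $\Lambda\subset A_{k+1}$ be the orthogonal complement of $U\cdot M$. Let $\Pi$ be the orthogonal projection of $S\otimes A_k$ onto
$$(U\otimes M)^\perp=(U^\perp\otimes A_k)\oplus(U\otimes M^\perp).$$
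For $\beta\in\Lambda$ we have $m^*\beta=\Pi m^*\beta$. Lemma 2 gives
$$\|\beta\|^2=\langle m^*\beta,\tilde\beta\rangle\le C\|m^*\beta\|\,\|\beta\|,$$
so $\|\beta\|\le C\|\Pi m^*\beta\|$. Summing the squares over an orthonormal basis of $\Lambda$, we obtain
$$\dim\Lambda\le C\|\Pi m^*\|_{HS}^2=C\|m\Pi\|^2_{HS},$$
where $\|\cdot\|_{HS}$ is the Hilbert–Schmidt norm.

Let $(P_a)$ and $(\alpha_b)$ be orthonormal bases of $U^\perp$ and $A_k$. By Lemma 3, the contribution of $U^\perp\otimes A_k$ to $\|m\Pi\|^2_{HS}$ is
$$\sum_{a,b}\|P_a\alpha_b\|^2=\int_Y\Big(\sum_a|P_a|^2\Big)\Big(\sum_b|\alpha_b|^2\Big)\le C\dim U^\perp .$$
In the same way, $U\otimes M^\perp$ contributes at most $C\dim M^\perp$. This proves assertion 3. ∎

### 1.3. Passage to a complete intersection

Let $F\in\mathcal V$. By Bertini's theorem, $r-1$ general linear combinations of the $F_i$ define a variety that is smooth outside $X_F$. It is also smooth along $X_F$, where the differentials of the $F_i$ are independent. This justifies the choice of $Y'$ in the introduction. Put
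$$K_k=H^0(Y',K_{Y'}\otimes L^k),$$
and let $S$ act on these spaces by restriction to $Y'$. We call a sheaf *acyclic* if its higher cohomology vanishes.

**Proposition 2.**

1. *The sheaf $\Omega^p_{Y'}\otimes L^k$ is acyclic for all $p$ and all $k\ge g+1$.*
2. *For $1\le k<\ell$ and all subspaces $U\subset S$ and $M\subset K_k$,*
$$\operatorname{codim}(U\cdot M,K_{k+1})\le\kappa\,(\operatorname{codim}U+\operatorname{codim}M).$$
3. *If $Z$ is the set of common zeros in $X_F$ of a subspace $U\subset S$, then $\deg Z\le g\kappa\operatorname{codim}U$.*

*Proof.* A sheaf with a finite left resolution by acyclic sheaves is acyclic, and the resolution stays exact on global sections.

The Koszul resolution of $\mathcal O_{Y'}$ shows that $\Omega_Y^p\otimes L^k|_{Y'}$ is acyclic for $k\ge r$. The conormal bundle $\mathcal C$ of $Y'$ is a sum of copies of $L^{-1}$, and there is an exact sequence
$$0\to \operatorname{Sym}^p\mathcal C\to\cdots\to\mathcal C\otimes\Omega_Y^{p-1}|_{Y'}\to\Omega_Y^p|_{Y'}\to\Omega^p_{Y'}\to0 .$$
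We may assume $p\le N+1$, so that $p+r\le g+1$. Assertion 1 follows.

The Koszul resolution and adjunction give surjections $A_{k+r-1}\to K_k$ for $k\ge1$, compatible with multiplication by $S$. Assertion 2 follows from Proposition 1, applied to the inverse image of $M$. Note that $k+r-1\le3g$.

For assertion 3, let $Z_m$ be the union of the $m$-dimensional components of $Z$. General sections $P_1,\dots,P_m\in S$ cut $Z_m$ in a set $\Sigma$ of $\deg Z_m$ distinct points, none of which lies on a component of another dimension. These points are isolated zeros of the ideal $\mathfrak b\subset\mathcal O_{Y'}$ generated by $f$, $U$ and the $P_i$.

Consider the multiplier ideal $\mathcal J=\mathcal J(\mathfrak b^{N+1})$. It is trivial outside the zeros of $\mathfrak b$. It is nontrivial at each point of $\Sigma$, because $\dim Y'=N+1$. The sheaf $L\otimes\mathfrak b$ is globally generated, so Nadel's theorem [La, §9.4] gives
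$$H^1(Y',K_{Y'}\otimes L^{N+2}\otimes\mathcal J)=0 .$$
Hence evaluation of $K_{N+2}$ on $\Sigma$ is surjective. Its kernel contains $U\cdot K_{N+1}$. Assertion 2 now gives $\deg Z_m\le\kappa\operatorname{codim}U$. We conclude by summing over $0\le m\le N$. ∎

## 2. The results on periods

### 2.1. Notation and reminders on residues

We fix $F$, $Y'$ and $f$ as above, and write $X=X_F$. By the Lefschetz theorem, $H^N(Y,\mathbb C)\to H^N(Y',\mathbb C)$ is an isomorphism. The residue map therefore sends $H^{N+1}(Y'\setminus X,\mathbb C)$ onto $H^N(X)_{\rm ev}$.

For $\lambda\in H^N(X)_{\rm ev}$, $k\ge1$ and $\alpha\in K_k$, put
$$\mu_k(\alpha)=\Big\langle\lambda,\operatorname{Res}\frac{\alpha}{f^k}\Big\rangle=\frac1{2\pi i}\int_\Gamma\frac\alpha{f^k}.$$
Here $\Gamma$ is a tube around a cycle, with complex coefficients, that is Poincaré dual to $\lambda$. When $f$ is replaced by a nearby section, the same tube computes the periods of the flat transport of $\lambda$.

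We need the reduction of pole order of Griffiths [Gri]. Let $\hat Y$ be the complement of the zero section in $L^{-1}|_{Y'}$. Sections of $L^k$ are functions of weight $k$ on $\hat Y$. Likewise, $K_k$ is the space of $(N+2)$-forms of weight $k$: one multiplies by $dz/z$, where $z$ is a local fibre coordinate.

**Lemma 4.** *Let $k\ge2$.*

1. *If $\eta$ is an $(N+1)$-form of weight $k-1$ on $\hat Y$, then $(k-1)\,\mu_k(df\wedge\eta)=\mu_{k-1}(d\eta)$.*
2. *If $k\ge\ell$, every element of $K_k$ has the form $df\wedge\eta$.*
3. *The classes $\operatorname{Res}(\alpha/f^\ell)$, for $\alpha\in K_\ell$, span $H^N(X)_{\rm ev}$.*

*Proof.* We have
$$d\Big(\frac{\eta}{f^{k-1}}\Big)=\frac{d\eta}{f^{k-1}}-(k-1)\frac{df\wedge\eta}{f^k}.$$
Integrating over the unit circle bundle above $\Gamma$ gives assertion 1.

Let $\mathcal P^p$ be the bundle on $Y'$ of $p$-forms of weight zero on $\hat Y$. It is an extension of $\Omega_{Y'}^{p-1}$ by $\Omega^p_{Y'}$. The form $df$ vanishes nowhere on $\hat Y$: this follows from Euler's identity off $X$, and from smoothness on $X$. So wedge product with $df$ gives an exact complex
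$$0\to L^{k-N-2}\to\mathcal P^1\otimes L^{k-N-1}\to\cdots\to\mathcal P^{N+2}\otimes L^k\to0 .$$
For $k\ge\ell$ we have $k-N-2\ge g+1$, so all its terms are acyclic by Proposition 2. The complex is then exact on global sections, which proves assertion 2.

The variety $Y'\setminus X$ is affine, so $H^{N+1}(Y'\setminus X,\mathbb C)$ is spanned by the forms $\alpha/f^k$ with $k$ large. Assertions 1 and 2, which hold for every $\lambda$, lower the pole order to $\ell$ without changing the residue class. This proves assertion 3. ∎

### 2.2. Monodromy of the linear family defined by the periods

**Proposition 3.** *The class $\lambda$ is carried by $Z(\lambda)$.*

Write $U=U(\lambda)$. Let $U^\circ\subset U$ be the Zariski open set of those $P$ for which $f+P$ defines a smooth hypersurface of $Y'$. It contains $0$.

**Lemma 5.** *The class $\lambda$ is invariant under $\pi_1(U^\circ,0)$.*

*Proof.* We first show that
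$$\mu_{\ell+k}(P^k\alpha)=0\qquad\text{for all }P\in U,\ \alpha\in K_\ell,\ k\ge1.\tag{3}$$
For $k=1$ this is the definition of $U$. Suppose that it holds for $k$. By Lemma 4 we can write $\alpha=df\wedge\eta$, and then
$$(\ell+k)\,\mu_{\ell+k+1}(P^{k+1}\alpha)=\mu_{\ell+k}\big(d(P^{k+1}\eta)\big)=\mu_{\ell+k}(P^k\alpha'),$$
where $\alpha'=(k+1)\,dP\wedge\eta+P\,d\eta$. This form lies in $K_\ell$, so the last term vanishes. This proves (3).

Fix $\alpha\in K_\ell$. On the universal cover of $U^\circ$, consider the holomorphic function
$$P\mapsto\Big\langle\lambda_P,\ \operatorname{Res}\frac{\alpha}{(f+P)^\ell}\Big\rangle,$$
where $\lambda_P$ is the flat transport of $\lambda$. Near the base point it equals
$$\sum_{k\ge0}\binom{-\ell}{k}\mu_{\ell+k}(P^k\alpha),$$
which is $\mu_\ell(\alpha)$ by (3). So the function is constant.

It follows that, for every $\gamma\in\pi_1(U^\circ,0)$, the class $\gamma\lambda-\lambda$ is orthogonal to all the classes $\operatorname{Res}(\alpha/f^\ell)$. These span $H^N(X)_{\rm ev}$, on which the intersection form is nondegenerate. Hence $\gamma\lambda=\lambda$. ∎

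*End of the proof of Proposition 3.* Let $B\subset Y'$ be the set of common zeros of $U$, so that $Z(\lambda)=X\cap B$. If $X\subset B$ there is nothing to prove. Otherwise, put
$$\mathcal X=\{(y,P)\in Y'\times U\ :\ f(y)+P(y)=0\}.$$
Let $\mathcal X_1\subset\mathcal X$ be the open set where $P\in U^\circ$, and $\mathcal X_2$ the open set where $y\notin B$. The first is smooth and projective over $U^\circ$, with connected fibres. The second is a bundle of affine spaces over $Y'\setminus B$. They meet, so their union is a smooth connected variety. Let $\overline{\mathcal X}$ be a smooth projective compactification of this union.

By Lemma 5 and the global invariant cycle theorem [D1, 4.1.1], $\lambda$ is the restriction of a class $\Theta\in H^N(\overline{\mathcal X},\mathbb C)$. The restriction of $\Theta$ to $\mathcal X_2$ lies in the lowest step of the weight filtration,
$$W_NH^N(\mathcal X_2,\mathbb C)=W_NH^N(Y'\setminus B,\mathbb C).$$
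This step is the image of $H^N(Y',\mathbb C)=H^N(Y,\mathbb C)$, by [D1, 3.2.17]. Restricting to $(X\setminus B)\times\{0\}\subset\mathcal X_2$ gives the proposition. ∎

### 2.3. The rank of the period matrix in a family

Near $F$, we identify the vanishing cohomology of all the fibres by flat transport.

**Proposition 4.** *Let $T\subset\mathcal V$ be a reduced irreducible analytic germ at $F$, of codimension $c$. Let $t\mapsto\lambda_t$ be a holomorphic map from $T$ to an affine subspace of $H^N(X)_{\rm ev}$ of dimension $q$. Suppose that $\lambda_t\in\mathrm{Fil}^1H^N(X_t)$ for all $t\in T$. Then*
$$\rho(\lambda_F)\le C(c+q).$$

*Proof.* Replace $T$ by a reduced irreducible component of its intersection with $\{(F_1,\dots,F_{r-1})\}\times S$. Then $Y'$ stays fixed, and $T$ is a germ of codimension at most $c$ in $S$.

Let $\mu_k^t$ denote the periods of $\lambda_t$ on $X_t$. For $k\ge2$, define
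$$b_k^t:S\times K_{k-1}\to\mathbb C,\qquad b_k^t(P,\alpha)=\mu^t_k(P\alpha).$$
These forms depend holomorphically on $t$. Let $\rho_k$ be the generic rank of $b_k^t$. Rank can only drop at special points, so $\rho(\lambda_F)\le\rho_{\ell+1}$.

Choose a smooth point $t$ of $T$ near which $b_2,\dots,b_{\ell+1}$ all have their generic ranks. Let $V\subset S$ be the subspace of the tangent space at $t$ on which the differential of $t\mapsto\lambda_t$ vanishes. Its codimension in $S$ is at most $c+q$. For $Q\in V$ and a fixed $\alpha\in K_k$, differentiation under the integral gives
$$\partial_Q\,\mu_k^t(\alpha)=-k\,\mu^t_{k+1}(Q\alpha).\tag{4}$$
We shall use the following fact twice: if a bilinear form vanishes on a product of two subspaces, its rank is at most the sum of their codimensions.

The residue of a form with a simple pole has type $(N,0)$, so it is orthogonal to $\mathrm{Fil}^1$. Thus $\mu_1$ vanishes identically on $T$. By (4), $b_2^t$ vanishes on $V\times K_1$. Hence
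$$\rho_2\le c+q .$$

Now let $2\le k\le\ell$. Let $U_k\subset S$ and $M_k\subset K_{k-1}$ be the left and right kernels of $b_k$. Near $t$, they form holomorphic subbundles of codimension $\rho_k$. Take local holomorphic sections $P$ of $U_k$ and $\alpha$ of $M_k$. Differentiating the identity $\mu_k(P\alpha)=0$ in a direction $Q\in V$ gives
$$k\,\mu^t_{k+1}(QP\alpha)=b_k^t(\partial_QP,\alpha)+b^t_k(P,\partial_Q\alpha).$$
The first term on the right vanishes because $\alpha\in M_k$. The second vanishes because $P\in U_k$. So $b_{k+1}^t$ vanishes on $V\times(U_k\cdot M_k)$, and Proposition 2 gives
$$\rho_{k+1}\le c+q+2\kappa\rho_k .$$
By induction, $\rho_{\ell+1}\le(1+2\kappa)^{\ell-1}(c+q)$. ∎

## 3. Proofs of the theorems

### 3.1. Families containing a given subvariety

Let $Z\subsetneq X$ be a closed subset, with irreducible components $Z_i$ of dimensions $m_i$. Let $\iota_i:\tilde Z_i\to X$ be resolutions of the $Z_i$. By [D2, 8.2.8], the kernel of $H^N(X)\to H^N(X\setminus Z)$ is the sum of the images of the Gysin maps $\iota_{i*}$. So $\lambda$ is carried by $Z$ if and only if
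$$\lambda=j^*\beta+\sum_i\iota_{i*}\gamma_i,\qquad\beta\in H^N(Y,\mathbb C),\quad\gamma_i\in H^{2m_i-N}(\tilde Z_i,\mathbb C).\tag{5}$$
After Tate twists, the right side defines a morphism of polarizable rational Hodge structures. This has two consequences.

- If $\lambda\in\mathrm{Fil}^p$, then by strictness we can take $\beta\in\mathrm{Fil}^p$ and $\gamma_i\in\mathrm{Fil}^{p-N+m_i}$.
- If $\lambda$ is a rational Hodge class, then by semisimplicity we can take $\beta$ and the $\gamma_i$ to be rational Hodge classes.

**Lemma 6.** *Let $\lambda\in H^N(X)_{\rm ev}$ be carried by $Z\subset X$, and let $T_Z=\{t\in\mathcal V: Z\subset X_t\}$.*

1. *The set $T_Z$ is a family of codimension at most $g^2\deg Z$, in which $\lambda$ is invariant.*
2. *If $\lambda\in\mathrm{Fil}^p$, then $\lambda$ stays in $\mathrm{Fil}^p$ along $T_Z$.*
3. *If $Z\ne X$, then $\lambda\in\mathrm{Fil}^1$.*

*Proof.* The set $T_Z$ is Zariski open in a linear subspace of $S^r$. A nondegenerate projective variety has degree greater than its codimension. Applying this to the image of $Z_i$ under the finite morphism defined by $S$, we see that $Z_i$ imposes at most $\deg Z_i+m_i\le g\deg Z_i$ conditions on $S$. This gives the bound on the codimension.

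If $Z=X$, the family is constant and the remaining claims are clear. Otherwise, the right side of (5) is defined on every $X_t$ with $t\in T_Z$, and it gives a global flat section. This proves assertions 1 and 2.

Finally, $\lambda$ is the projection of $\sum\iota_{i*}\gamma_i$ to the vanishing cohomology. This sum lies in $\mathrm{Fil}^1$ because every $m_i$ is less than $N$, and the projection is a morphism of Hodge structures. This proves assertion 3. ∎

**Lemma 7.** *An irreducible subvariety $Z\subset X$ of dimension $m>N/2$ has degree at least $\delta_{m+r}$.*

*Proof.* The class of $Z$ lies in $H^{2N-2m}(X,\mathbb Z)$, and $2N-2m<N$. By the Lefschetz theorem, this class is $j^*\beta$ for an integral Hodge class $\beta$ on $Y$. Hence $\deg Z=L^{m+r}\cdot\beta$, and this number is positive. ∎

### 3.2. Proof of Theorem 1

By Proposition 3, $\lambda$ is carried by $Z(\lambda)$. The space $U(\lambda)$ has codimension $\rho(\lambda)$ in $S$. So Proposition 2 gives
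$$s(\lambda)\le\deg Z(\lambda)\le g\kappa\,\rho(\lambda).$$

For the reverse inequality, let $Z$ be a closed subset of degree $s(\lambda)$ carrying $\lambda$. If $Z=X$, then
$$\rho(\lambda)\le\dim S\le L^g+g\le Cs(\lambda).$$
If $Z\ne X$, Lemma 6 shows that $\lambda$ stays in $\mathrm{Fil}^1$ along $T_Z$. Proposition 4, applied to the germ of $T_Z$ with $q=0$, gives $\rho(\lambda)\le Cs(\lambda)$. ∎

Theorem 1 and Proposition 4 together give, under the hypotheses of that proposition,
$$s(\lambda_F)\le C(c+q).\tag{6}$$
This inequality holds at every $F\in\mathcal V$. Indeed, a constant linear change of the equations, applied to all of $T$, makes $Y'$ smooth and changes neither side.

### 3.3. Proof of Theorem 2

The converse is assertion 1 of Lemma 6. For the direct statement, let $\mathbb H$ be the variation of Hodge structure on $T$ given by the vanishing cohomology. Let $\mathbb E\subset\mathbb H$ be the local subsystem of rank $h$ generated by $\lambda$. We first enlarge $\mathbb E$ to a subvariation.

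By [D3, 1.12 and 1.13], there is an isomorphism of complex variations
$$\mathbb H=\bigoplus_i\mathbb S_i\otimes W_i,$$
where the $\mathbb S_i$ are irreducible and pairwise non-isomorphic as local systems, and the $W_i$ are constant complex Hodge structures. Since $\mathbb H$ has at most $N+1$ nonzero Hodge components, so has each $W_i$.

We have $\mathbb E=\bigoplus\mathbb S_i\otimes E_i$ for subspaces $E_i\subset W_i$. Replace each $E_i$ by the sum of its projections to the Hodge components of $W_i$. Then add to the resulting local system its complex conjugate in $\mathbb H$. We obtain a subvariation $\mathbb E'\supset\mathbb E$, stable under conjugation, of rank $q\le2(N+1)h$.

At the base point, write $\lambda=\lambda_1+\overline{\lambda_2}$, where $\overline{\lambda_2}$ is the component of $\lambda$ of type $(0,N)$. Since $N\ge1$, both $\lambda_1$ and $\lambda_2$ lie in $\mathrm{Fil}^1\mathbb E'$. Extend each of them to a local holomorphic section of the bundle $\mathrm{Fil}^1\mathbb E'$. In a flat trivialization, these sections take values in a fixed vector space of dimension $q$. So (6) gives $s(\lambda_i)\le C(c+q)$.

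A class and its conjugate are carried by the same subsets, and a sum of two classes is carried by the union of subsets carrying them. Therefore
$$s(\lambda)\le s(\lambda_1)+s(\lambda_2)\le C(c+h).\qquad∎$$

### 3.4. Proof of Theorem 3

Apply (6), with $q=0$, to an irreducible component of largest dimension of the germ where $\lambda$ stays in $\mathrm{Fil}^p$. This gives $s(\lambda)\le Cc_p(\lambda)$. Lemma 6 gives $c_p(\lambda)\le g^2s(\lambda)$. This proves assertion 1.

Under the hypothesis of assertion 2, $\lambda$ is thus carried by a subset $Z$ of degree less than $\delta_{n+r+2}$. By Lemma 7, every component of $Z$ has dimension at most $n+1$. In particular $Z\ne X$, since $n\ge2$. Choose a decomposition (5) into rational Hodge classes. Each nonzero $\gamma_i$ has degree $2m_i-2n\in\{0,2\}$. It is therefore a multiple of the fundamental class or, by the Lefschetz theorem on $(1,1)$-classes, the class of a divisor with rational coefficients. So $\sum\iota_{i*}\gamma_i$ is algebraic, which proves assertion 2.

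For assertion 3, let $Z$ carry $\lambda$. Suppose that all its components have dimension $m_i<p$. Then
$$\mathrm{Fil}^{p-N+m_i}H^{2m_i-N}(\tilde Z_i)=0 .$$
So (5) gives $\lambda=j^*\beta$, and hence $\lambda=0$, contrary to the hypothesis. Thus $Z$ has a component of dimension at least $p>N/2$. Lemma 7 gives $s(\lambda)\ge\delta_{p+r}$, and we conclude by assertion 1. ∎

### 3.5. Proof of Theorem 4

Bauer [B, Theorem 1], extending work of Buser and Sarnak, proved the following. In every polarization type there is an abelian variety whose shortest nonzero period has squared length at least $\pi^{-1}(2L^g)^{1/g}$, measured with the Hermitian form of $L$. The corresponding metric is flat, and $L^g=g!\,D$. So for $D\ge D_0(g)$, this abelian variety has scale at least $R_g$.

The conclusions of Proposition 1, with its constant $\kappa$, are Zariski open conditions in a family of polarized abelian varieties. Indeed, global generation is open, and assertion 2 holds on every abelian variety. For assertion 3, the spaces $S$ and $A_k$ form vector bundles over the base. The pairs $(U,M)$ that violate the inequality form a closed subset of a finite union of products of relative Grassmannians, and these are proper over the base.

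The moduli space of a given type is irreducible. So the conclusions of Proposition 1, and with them Theorems 1–3, hold for the general $(Y,L)$ of that type.

On a very general $Y$, the rational Hodge classes are the multiples of the powers of $c_1(L)$ [Ma], and so they are algebraic. In a symplectic basis we have $c_1(L)=\sum d_i\,dx_i\wedge dy_i$, with $d_1\mid\cdots\mid d_g$. The integral Hodge classes of degree $2k$ are therefore generated by $c_1(L)^k/(k!\,d_1\cdots d_k)$. Hence
$$\delta_{g-k}=\frac{g!}{k!}\cdot\frac{D}{d_1\cdots d_k}.$$
Since $g-(n+r+2)=n-2$, assertion 1 follows from Theorem 3.

Now let the type be $(1,\dots,1,D)$. Every subvariety of $Y$ of dimension $m\ge1$ has degree at least $\delta_m\ge D$. As $N\ge1$, formula (5) shows that a finite set carries no nonzero vanishing class. Thus
$$s(\lambda)\ge D\qquad\text{for every nonzero }\lambda\in H^N(X_F)_{\rm ev}.$$
Theorem 2 gives $c+h\ge D/C$, which is the assertion on monodromy.

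By Theorem 3, every component of the Hodge locus of a nonzero vanishing Hodge class has codimension at least $D/C$. These components are countable in number, and they are algebraic by [CDK]. Outside their union, $X_F$ has no nonzero vanishing Hodge class. The weak and hard Lefschetz theorems then show that every Hodge class of $X_F$ is a multiple of a power of $c_1(L)$. ∎
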